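\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}

\numberwithin{equation}{section}

{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}}

\newcommand{\PP}{{\mathcal{P}}}
\newcommand{\UU}{{\mathcal{U}}}
\newcommand{\VV}{{\mathcal{V}}}
\newcommand{\TT}{{\mathcal{T}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\Cc}{{\mathbb{C}}}
\newcommand{\Rr}{{\mathbb{R}}}
\newcommand{\Zz}{{\mathbb{Z}}}
\newcommand{\la}{{\lambda}}
\newcommand{\ep}{{\epsilon}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Robust aperiodicity in outer billiards]
{Robust aperiodicity in polygonal outer billiards}
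\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for every large $d$ there is an open set of convex $d$-gons, almost all of which have a region filled by non-periodic outer billiard orbits that accumulate on the boundary of the polygon. Such open sets exist near every convex body. We also show that every polygon exchange is a first return map of a polygonal outer billiard, and that every injective piecewise homothetic contraction is a first return map of an outer billiard with contraction.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The study of outer billiards goes back to B.~Neumann and J.~Moser \cite{N59,M78}. Here the table is a convex $d$-gon $P\subset\Cc$. We say that a point $z\notin P$ \emph{sees} the vertex $v$ if $P\setminus\{v\}$ lies strictly to the left of the oriented line from $z$ to $v$. For $0<\la\leq1$ we put
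$$
T_{P,\la}(z)=-\la z+(1+\la)v\quad\text{if $z$ sees $v$.}
$$
This defines $T_{P,\la}$ outside $P$, except on $d$ \emph{singular} half-lines which extend the sides. The map $T_P:=T_{P,1}$ is the \emph{outer billiard map} of $P$. For $\la<1$ one speaks of the outer billiard \emph{with contraction} $\la$. We regard the space $\PP_d$ of convex $d$-gons as an open subset of $\Cc^d$, with its Lebesgue measure.

With contraction, the typical dynamics is simple. Gaiv\~ao \cite{G17} proved that for almost every $(P,\la)\in\PP_d\times(0,1)$ there are finitely many periodic orbits, which attract all other orbits. See \cite{DGG15,J15b} for special tables and \cite{GP24} for other piecewise contractions. Exceptional pairs exist: Jeong \cite{J15} found some with an attracting Cantor set.

Much less is known about the typical table when $\la=1$. The central problem, recalled in \cite{DGG15,G17}, is the Neumann--Moser question: can an orbit accumulate on the boundary of the polygon, or at infinity? Every polygon has periodic orbits \cite{T07}, and a polygon with rational vertices has no other orbits \cite{VS87,Ko89,GS92}. Non-periodic orbits are known for the regular pentagon \cite{T95} and for all regular polygons with $d\neq3,4,6$ \cite{BKRT}. Schwartz \cite{S09} proved that irrational kites have orbits which accumulate both at a vertex and at infinity. Trapezoids were analysed in \cite{Ge05}. All these tables lie in a set of measure zero. As far as we know, it has not been excluded that every orbit of almost every polygon is periodic, which would be the analogue for $\la=1$ of the theorem of \cite{G17}.

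We show that this analogue is false. The mechanism is the following.

\begin{definition}\label{def:island}
A polygon $H$ is a \emph{toral island} of $T_P$ if $H$ is a fundamental domain of a lattice $\Lambda\subset\Cc$ and, outside finitely many segments, the first return map of $T_P$ to $H$ has bounded return time and is a translation of the torus $\Cc/\Lambda$. The island is \emph{minimal} if this translation is minimal.
\end{definition}

\begin{theorem}\label{th:main1}
Let $K\subset\Cc$ be a convex body and $\delta>0$. For every sufficiently large $d$ there is a non-empty open set $\UU\subset\PP_d$, consisting of polygons at Hausdorff distance less than $\delta$ from $K$, with the following properties.
\begin{enumerate}
\item Every $P\in\UU$ has a toral island $H_P$, one of whose sides is contained in a side of $P$.
\item For almost every $P\in\UU$ the island is minimal.
\end{enumerate}
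\end{theorem}

For the polygons in (2), every point of $H_P$ outside a countable union of lines has an orbit which is dense in $H_P$, and which therefore accumulates on a whole segment of $\partial P$. In particular the periodic points are not dense, and the non-periodic points have positive area. Thus the boundary half of the Neumann--Moser question has a positive answer for a set of tables of positive measure. The half concerning infinity is not settled here: the orbits that we construct are bounded. Our $d$ is large, and we say nothing about polygons outside the open sets $\UU$.

If we give up openness, then much more than torus translations can be realized.

\begin{definition}\label{def:ph}
Let $X$ be a union of finitely many disjoint bounded open convex polygons $D_j$. A \emph{piecewise homothety of ratio $\mu\in(0,1]$} is an injective map $F\colon X\to\overline X$ which agrees on each $D_j$ with a map $F_j(z)=\mu z+c_j$. For $\mu=1$ it is called a \emph{polygon exchange}.
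\end{definition}

\begin{theorem}\label{th:main2}
Let $F\colon X\to\overline X$ be a piecewise homothety of ratio $\mu$ and let $K$ be a convex body. There are a convex polygon $P$ arbitrarily close to $K$, an integer $N\geq1$ and a homothety $h$ such that, for $\la=\mu^{1/N}$,
$$
T_{P,\la}^N\circ h=h\circ F
$$
on $X$ outside finitely many segments. Moreover, $N$ is the first return time to $h(\overline X)$.
\end{theorem}

So every polygon exchange occurs in a polygonal outer billiard. This includes the product of any interval exchange with the identity, for instance the minimal exchanges of \cite{K77} which are not uniquely ergodic. For $\la<1$, the exceptional pairs in the theorem of \cite{G17} can be as complicated as an arbitrary piecewise homothety. Here is an example.

\begin{corollary}\label{cor:attractors}
Arbitrarily close to any convex body there is a polygon $P$ such that, for some $\la<1$, the map $T_{P,\la}$ has infinitely many non-periodic $\omega$-limit sets, each of which attracts an open set.
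\end{corollary}

Interval exchanges have been embedded in other planar piecewise isometries in \cite{AGPR}, and realized symbolically by piecewise contractions of the interval in \cite{P19}. Our construction takes place near a Fagnano orbit \cite{T99}, where a rescaling of the outer billiard is a product of monotone shears. The main difficulty in Theorem~\ref{th:main1} is that the sides of an island must return exactly to the singular set, and a generic perturbation of $P$ destroys such coincidences. It is well known that a periodic orbit survives perturbations if it uses each vertex equally often at even and at odd times. The same alternating count underlies Schwartz's arithmetic graph \cite{S09}. Our key step, Proposition~\ref{prop:wires}, is to build connections which obey this rule at all auxiliary vertices and which still join prescribed points.

The paper is organized as follows. Section~\ref{sec:itineraries} encodes a piecewise homothety by a finite directed graph. Section~\ref{sec:shears} relates outer billiards to products of shears. The connections are constructed in Section~\ref{sec:singular}. Theorem~\ref{th:main2} and its corollary are proved in Section~\ref{sec:proof2}, and Theorem~\ref{th:main1} in Section~\ref{sec:proof1}.

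\section{Itineraries}\label{sec:itineraries}

We write $[z,w]=\im(\bar zw)$, so that $[z,w]>0$ when $w$ points to the left of $z$. In this section every line is oriented by a vector with argument in $[0,\pi)$. It then has a left side and a right side.

Let $F$ be a piecewise homothety of ratio $\mu$. Let $\ell_1,\dots,\ell_s$ be the lines containing the sides of the polygons $D_j$, and $\ell_1',\dots,\ell_{s'}'$ those containing the sides of the polygons $F(D_j)$. We build two rooted trees by successive cuts, always discarding empty parts.

For the first tree, cut $X$ by $\ell_1$, cut each of the resulting parts by $\ell_2$, and so on. After $s$ steps each part lies in a single $D_j$. Continue by cutting it with $F_j^{-1}(\ell_1'),\dots,F_j^{-1}(\ell_{s'}')$. For the second tree, cut $F(X)$ by $\ell_1',\dots,\ell_{s'}'$, and then cut each part contained in $F(D_j)$ by $F_j(\ell_1),\dots,F_j(\ell_s)$. Both trees have depth $s+s'$. The map $F$ sends the leaves of the first tree bijectively onto the leaves of the second.

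The vertices of these trees other than the leaves are called \emph{nodes}. They are \emph{splitting} nodes in the first tree and \emph{merging} nodes in the second. Each node $\nu$ comes with the line $\ell_\nu$ by which it is cut, and we choose a base point $z_\nu\in\ell_\nu$. The edges from $\nu$ to its children are labelled \emph{left} or \emph{right}.

Orient the first tree away from its root and the second towards its root. Fuse each pair of edges ending at corresponding leaves into a single edge. Finally, add an edge $\gamma_0$ from the second root to the first root $\nu_0$. The resulting directed graph is the \emph{circuit} of $F$, and its edges are \emph{wires}. A splitting node has one incoming wire and at most two outgoing wires, which carry different labels at that node. For a merging node it is the other way round.

Put $L=2(s+s')$ and $\eta=\mu^{1/L}$. Let $\Gamma\subset X$ be the finite union of segments removed by the cuts of the first tree. A point $z\in X\setminus\Gamma$ has an \emph{itinerary} $\nu_0,\nu_1,\dots,\nu_L=\nu_0$. It goes down the first tree to the leaf containing $z$, up the second tree from the leaf containing $F(z)$, and back along $\gamma_0$. Define the \emph{local coordinates} of $z$ by
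$$
\zeta_t=\begin{cases}\eta^t(z-z_{\nu_t}),&0\leq t<L/2,\\ \eta^{t-L}(F(z)-z_{\nu_t}),&L/2\leq t\leq L.\end{cases}
$$

\begin{lemma}\label{lem:circuit}
There are vectors $c_\gamma$, one for each wire, such that
$$
\zeta_{t+1}=\eta\zeta_t+c_\gamma
$$
whenever the itinerary goes from $\nu_t$ to $\nu_{t+1}$ along $\gamma$. For $t<L$, the point $z_{\nu_t}+\zeta_t$ lies on the side of $\ell_{\nu_t}$ given by the label which the itinerary uses at $\nu_t$.
\end{lemma}

\begin{proof}
Both claims follow from the definitions. For a wire joining the two trees, note that it determines the piece $D_j$ and that $\eta^{-L/2}F_j(z)=\eta^{L/2}z+\eta^{-L/2}c_j$.
\end{proof}

We shall need one family of polygon exchanges. Let $t=(t_1,t_2,t_3)\in\Cc^3$ with $t_1=a_1-ib_1$ and $t_2=-a_2-ib_2$, where $a_j,b_j>0$. Put $\Lambda_t=\Zz t_1+\Zz t_2$ and
$$
H_t=\big([0,a_1]\times[0,b_2]\big)\cup\big([-a_2,0]\times[0,b_1]\big).
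$$
This is a standard fundamental domain of $\Lambda_t$. Indeed, the top sides of the two rectangles, translated by $t_2$ and $t_1$, tile the base $[-a_2,a_1]$. So the image of $H_t$ in $\Cc/\Lambda_t$ is invariant under the upward vertical flow. It is therefore the whole torus when $a_1/a_2$ is irrational, and by continuity in all cases. Finally, the area of $H_t$ equals the covolume of $\Lambda_t$. Let $F_t$ be the polygon exchange on $H_t$ which represents the translation of $\Cc/\Lambda_t$ by $t_3$.

For an integer vector $k$ and a tuple $t$ of complex numbers we write $k\cdot t=\sum_jk_jt_j$.

\begin{lemma}\label{lem:torus}
There is a non-empty open set $\TT\subset\Cc^3$, invariant under multiplication by positive numbers, such that the maps $F_t$, $t\in\TT$, have circuits with the same labelled graph. Each line $\ell_\nu$ is either horizontal for all $t$ or vertical for all $t$. Moreover, $z_{\nu_0}=0$ and $c_\gamma=k_\gamma\cdot t$, where $k_\gamma\in\Zz^3$ does not depend on $t$.
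\end{lemma}

\begin{proof}
Choose $t^0$ so that the real parts of $t_1^0,t_2^0,t_3^0$ are rationally independent, and so are the imaginary parts. For $t$ near $t^0$, only a fixed finite collection of the translates of $H_t-t_3$ by $\Lambda_t$ can meet $H_t$. As pieces $D_j$ we take the rectangles into which the lines containing the sides of these translates, and of $H_t$, divide $H_t$. All lines in the construction of the circuit are then horizontal or vertical, and each passes through a point $k\cdot t$ with $k$ in a fixed finite subset $E\subset\Zz^3$. We use such points as base points, and we take $\ell_1=\Rr$ with base point $0$.

The whole construction is determined by the order of the real parts and the order of the imaginary parts of the points $k\cdot t$, $k\in E$. There are no ties at $t^0$, so these orders are constant near $t^0$. They are also unchanged by positive scaling.
\end{proof}

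\section{Shears}\label{sec:shears}

A \emph{shear} in the direction of a unit vector $u$ is a map
$$
S(\zeta)=\zeta+g([u,\zeta])\,u,
$$
where $g$ is a non-decreasing step function with finitely many jumps. The maximal open regions on which $S$ is a translation are its \emph{strips}. The identity is a shear with a single strip. The \emph{slide} by a vector $e\neq0$ is the shear which adds $e$ when $[e,\zeta]>0$ and does nothing when $[e,\zeta]<0$. A conjugate of a shear by $\zeta\mapsto c\zeta$, with $c\neq0$ real, is again a shear in the same direction.

Let $Q$ be a convex polygon with vertices $q_0,\dots,q_{M-1},q_M=q_0$ in counterclockwise order. Let $u_m$ be the unit vector along the side from $q_m$ to $q_{m+1}$. Let $o_m$ be the point of this side for which $q_{m+1}=-\la q_m+(1+\la)o_m$. Suppose that for each $m$ we are given a shear $S_m$ in the direction $u_m$. For small $\ep>0$ we use the charts
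$$
h_m(\zeta)=q_m+\ep(-\la)^m\zeta,\qquad 0\leq m\leq M.
$$

\begin{lemma}\label{lem:scaling}
For small $\ep$ there is a convex polygon $P_\ep$ with one vertex for each strip of each $S_m$. This vertex tends to $o_m$ as $\ep\to0$, and the following holds.
\begin{enumerate}
\item If $C$ is a compact subset of a strip of $S_m$ and $\ep$ is small enough, then all points of $h_m(C)$ see the corresponding vertex, and
$$
h_{m+1}^{-1}\circ T_{P_\ep,\la}\circ h_m=S_m+O(\ep)\quad\text{on }C.
$$
The error term is a constant vector.
\item If $S_m$ is a slide or the identity, then the error term is zero, and $C$ may be any bounded subset of the strip.
\item Both statements remain true if vertices belonging to the other shears $S_m$ are moved by $O(\ep^2)$ in the direction $u_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m$. Write $u=u_m$, $l=|o_m-q_m|$ and $(-\la)^m\zeta=(x+iy)u$. In these coordinates $S_m$ adds $g_ju$ when $y_j<y<y_{j+1}$, where $g_0<\dots<g_r$ and $-\infty=y_0<y_1<\dots<y_{r+1}=\infty$. Define
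$$
v_j=o_m+\ep a_ju+\ep^2b_j\,iu,\qquad a_j=-\frac{\la g_j}{1+\la},
$$
where $b_0=0$ and $l(b_j-b_{j-1})=y_j(a_{j-1}-a_j)$. Let $P_\ep$ be the convex hull of these points, for all $m$.

The points belonging to the other sides of $Q$ lie to the left of the line $q_m+\Rr u$, at a distance bounded below. Hence $z=h_m(\zeta)$ sees the point $v_j$ for which $v_j-z$ has the smallest slope relative to $u$, if this point is unique. The slope is
$$
\frac{\ep^2b_j-\ep y}{l+\ep(a_j-x)}=-\frac{\ep y}{l}+\frac{\ep^2}{l^2}\,(lb_j+ya_j-xy)+O(\ep^3).
$$
The difference between $lb_j+ya_j$ and $lb_{j-1}+ya_{j-1}$ is $(y_j-y)(a_{j-1}-a_j)$. So $z$ sees $v_j$ when $y$ lies in a compact subset of $(y_j,y_{j+1})$ and $\ep$ is small. In particular, every $v_j$ is a vertex of $P_\ep$. Moreover,
$$
-\la z+(1+\la)v_j=q_{m+1}-\la\ep\,(x+iy+g_j)u+(1+\la)\ep^2b_j\,iu.
$$
This proves (1). In case (2) all $b_j$ vanish, and the comparison of the slopes is decided exactly by the sign of $y$. The motions in (3) change $a_j$ by $O(\ep)$, which changes the slopes only by $O(\ep^3)$.
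\end{proof}

To make orbits touch the table, we let one side of $Q$ degenerate. Take $\la=1$ and $0<\phi<\pi/4$, and suppose that
$$
q_0=q_1,\qquad u_0=1,\qquad u_1=e^{i\phi},\qquad u_{M-1}=e^{-i\phi}.
$$
Suppose also that $S_0$ is the slide by $1$, and that $S_1$ and $S_{M-1}$ are the identity. Fix $A\in\Rr$. We replace the chart $h_0$ by
$$
h_0(\zeta)=q_0+\ep(\zeta-2A),\qquad\text{so that}\quad h_1(\zeta)=h_0(2A-\zeta),
$$
and we assign to $S_0$ the vertices $v_0=h_0(A)$ and $v_0'=h_0(A-\frac12)$. The other vertices are defined as before, and the proof of Lemma~\ref{lem:scaling} is unchanged for $2\leq m\leq M-2$. Put
$$
\CC=\{\zeta\neq0\colon|\arg\zeta|<\phi\},\qquad W=A-1-\CC .
$$

\begin{lemma}\label{lem:corner}
Let $\ep$ be small and $T=T_{P_\ep}$. In each of the following cases the point $2o_{M-1}-h_0(\zeta)$ sees $o_{M-1}$, and so is mapped to $h_0(\zeta)$. In each case the last point $h_1(\cdot)$ mentioned sees $o_1$.
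\begin{enumerate}
\item If $\zeta$ lies in a compact subset of $W$ and $\im\zeta\neq0$, then $Th_0(\zeta)=h_1(S_0\zeta)$.
\item If $\zeta$ is close to $A-\frac34$ and $\im\zeta>0$, then $h_0(\zeta)$ sees $v_0'$, its image sees $v_0$, and $T^2h_0(\zeta)=h_1(2A-1-\zeta)$.
\item If $\zeta$ is close to $A-\frac14-i$, no reflection takes place near $q_0$, and $h_0(\zeta)=h_1(2A-\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the chart $h_0$, and $V$ denotes either $A$ or $A-\frac12$. For small $\ep$ there are three conditions to check.

First, the chord through $o_{M-1}$ which ends at $\zeta$ has direction $e^{-i\phi}+O(\ep)$. It leaves $v_0$ and $v_0'$ on its left if $[e^{-i\phi},V-\zeta]>0$ for both $V$. Second, the chord through $o_1$ which starts at $\xi$ leaves them on its left if $[e^{i\phi},V-\xi]>0$ for both $V$. Third, suppose that $\xi$ is reflected in $V$, where $V=A$ if $\im\xi<0$ and $V=A-\frac12$ if $\im\xi>0$. This reflection is correct if $V-\xi\in\CC$. Indeed, the other of the two vertices is then on the left of the chord, and so is the rest of $P_\ep$, because $Q-q_0$ lies in the sector $\phi\leq\arg\leq\pi-\phi$.

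In case (1) we have $x-\zeta\in\CC$ for every real $x\geq A-1$. This gives the first and third conditions. It gives the second too, since the image $\xi=2V'-\zeta$ satisfies $\xi-V=(2V'-V)-\zeta$ with $2V'-V\geq A-1$. In case (2) the successive points are close to $A-\frac34$, $A-\frac14$ and $A+\frac14$. The first is above the real axis and the second below it, and all three conditions hold. In case (3) the vectors $V-\zeta$ are close to $i\pm\frac14$, so the first two conditions hold with $\xi=\zeta$.
\end{proof}

Five shears suffice to rearrange any finite configuration. The proof uses the familiar second order recurrence for the orbits of twist maps.

\begin{lemma}\label{lem:rearrange}
Let $u$ be a unit vector, $C_1,\dots,C_r\subset\Cc$ finite sets and $w_1,\dots,w_r\in\Cc$. Suppose that the sets $C_j$ lie on $r$ distinct lines parallel to $u$, one on each, and that the same is true of the sets $C_j+w_j$. Then for every small $\theta>0$ there are five shears, in the directions $e^{im\theta}u$ for $m=1,\dots,5$, whose composition translates each $C_j$ by $w_j$. At each of the five steps, the current image of $C_j$ lies in a single strip, and different $j$ use different strips.
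\end{lemma}

\begin{proof}
Put $u_m=e^{im\theta}u$, so that $u_{m+1}+u_{m-1}=2\cos\theta\,u_m$. Suppose that $\zeta^{m+1}=\zeta^m+g^mu_m$ for $1\leq m\leq5$. Put $y^m=[u_m,\zeta^m]$ for $1\leq m\leq6$ and $y^0=[u_0,\zeta^1]$. Then $\zeta^m$ is determined by $(y^{m-1},y^m)$, and
\begin{equation}\label{eq:FK}
g^m\sin\theta=2\cos\theta\,y^m-y^{m-1}-y^{m+1}.
\end{equation}
Conversely, any numbers $y^0,\dots,y^6$ arise in this way, with $g^m$ given by \eqref{eq:FK}.

Choose $\zeta_j\in C_j$ and prescribe $\zeta_j^1=\zeta_j$ and $\zeta_j^6=\zeta_j+w_j$. This fixes vectors $y^0,y^1,y^5,y^6\in\Rr^r$. As $\theta\to0$, the first two tend to $\alpha=([u,\zeta_j])_j$ and the last two to $\beta=([u,\zeta_j+w_j])_j$. Each of $\alpha$ and $\beta$ has distinct entries. Choose $c>0$ such that $\alpha+c\beta$ has distinct entries. For a small $c'>0$ put
$$
y^2=-\alpha,\qquad y^3=c'(\alpha+c\beta),\qquad y^4=-c\beta .
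$$
As $\theta\to0$, the right hand sides of \eqref{eq:FK} for $m=1,\dots,5$ tend to
$$
2\alpha,\quad-3\alpha-y^3,\quad(1+2c')(\alpha+c\beta),\quad-(1+2c)\beta-y^3,\quad(1+c)\beta .
$$
So, if $c'$ and then $\theta$ are small, the entries of $g^m$ are distinct and ordered in the same way as those of $y^m$. The entries of $y^m$ are separated uniformly in $\theta$, whereas $[u_m,\cdot]$ varies by $O(\theta)$ on any translate of $C_j$. Hence there is a non-decreasing step function which equals $g_j^m$ near the projection of $C_j+\zeta_j^m-\zeta_j$, for every $j$. It defines the $m$-th shear.
\end{proof}

Finally, we attach a circuit to a product of slides. Let $e=(e_1,\dots,e_k)$ be non-zero vectors with strictly increasing arguments in $[0,\pi)$. Let $\Sigma$ be the slide by $e_1$, followed by the slide by $e_2$, and so on. A point is \emph{regular} if it meets no discontinuity line in this process. Near a regular point $\zeta$ the map $\Sigma$ is the translation by $\sigma(\zeta)\cdot e$, where $\sigma(\zeta)\in\{0,1\}^k$ records which slides act.

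Let $\one_1,\dots,\one_k$ be the standard basis of $\Zz^k$ and put $f_j=\one_1+\dots+\one_{j-1}$. Far out in the direction $e_j$, the slides before the $j$-th act and the slides after it do not. Hence, if $a$ is a large integer and $|\zeta|\leq1$, then
\begin{equation}\label{eq:port}
\Sigma\big((a\one_j-f_j)\cdot e+\zeta\big)=\begin{cases}ae_j+\zeta,&[e_j,\zeta]<0,\\(a+1)e_j+\zeta,&[e_j,\zeta]>0.\end{cases}
\end{equation}

Consider a circuit in which each line $\ell_\nu$ is parallel to some $e_j$. Give each node its own large integer $a$, choosing these integers far apart. We assign to each wire $\gamma$ a start $\tilde s_\gamma\in\Zz^k$ and an end $\tilde p_\gamma\in\Zz^k$ by the following rules.
\begin{itemize}
\item At a splitting node, the incoming wire ends at $a\one_j-f_j$. The right outgoing wire starts at $a\one_j$, and the left one at $(a+1)\one_j$.
\item At a merging node, the right incoming wire ends at $a\one_j-f_j$, and the left one at $(a-1)\one_j-f_j$. The outgoing wire starts at $a\one_j$.
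\end{itemize}
The points $s_\gamma=\tilde s_\gamma\cdot e$ are distinct, and so are the points $p_\gamma=\tilde p_\gamma\cdot e$. Suppose that $\gamma$ enters a node and $\gamma'$ leaves it, and that $|\zeta|\leq1$ lies on the side of $\Rr e_j$ given by the label used at that node. Then \eqref{eq:port} gives
\begin{equation}\label{eq:node}
\Sigma(p_\gamma+\zeta)=s_{\gamma'}+\zeta .
\end{equation}

\section{Singular connections}\label{sec:singular}

A wire has to carry a small polygon from one singular line to another. In this section we realize wires by orbit segments in which the contributions of all auxiliary shears cancel.

Let $\Sigma$ be as above, with all arguments of the $e_j$ in $[0,\pi/2]$. Let $0<\phi<\pi/4$ and $W=A-1-\CC$. We assume that $A$ is so large that, for some $a$ for which \eqref{eq:port} holds, $W$ contains the closed unit discs about the points $(a\one_j-f_j)\cdot e$, $1\leq j\leq k$.

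\begin{proposition}\label{prop:wires}
Let $(s_\gamma,p_\gamma,\kappa_\gamma)\in\Cc\times\Cc\times\Zz^k$ be finitely many triples. Suppose that the $s_\gamma$ are distinct, that the $p_\gamma$ are distinct, and that $\kappa_\gamma\cdot e=p_\gamma-s_\gamma$. Then there is a composition $R$ of fifteen shears, whose directions have increasing arguments in $(\pi-\phi,\pi)$, with the following property.

For each $\gamma$ there are regular points $z_1,\dots,z_{2n-1}\in W$, with $n$ depending on $\gamma$, such that, writing $z_{2n}=p_\gamma$, $s_0=s_\gamma$ and $s_j=\Sigma z_j$ for $0<j<2n$:
\begin{enumerate}
\item each $s_j$ passes through strips of the fifteen shears, and $z_{j+1}=2A-R(s_j)$;
\item each strip of each of these shears is used by as many $s_j$ with even $j$ as with odd $j$;
\item $\sum_{j=1}^{2n-1}(-1)^j\sigma(z_j)=\kappa_\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
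Choose unit vectors $u,u',u''$ with increasing arguments in $(\pi-\phi,\pi)$. We may assume that no two $s_\gamma$ lie on a line parallel to $u$, and that no two $p_\gamma$ lie on a line parallel to $u''$. Sufficiently far along any ray with direction $u$ or $u''$, all points are regular, lie in $W$, and have $\sigma=(1,\dots,1)$.

\emph{Step 1: chains.} Let $z,z'\in W$ be regular. We call $(z,z')$ an \emph{input link} if $z-z'\in\Rr u''$, and an \emph{output link} if $\Sigma z-\Sigma z'\in\Rr u$. An input link has weight $0$, and an output link has weight $\sigma(z)-\sigma(z')$. The weight of a chain of links is the sum of the weights of its links. We claim that any two regular points of $W$ are joined by a chain of any prescribed weight in $\Zz^k$.

Consider first the relation of being joined by a chain of weight zero. Its classes are open, because $\Sigma$ is locally a translation and $u,u''$ are independent. All regular points of $W$ on a line parallel to $u''$ belong to one class, and every such line contains some. So the classes partition the connected set of lines parallel to $u''$ into open sets, and there is only one class.

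Next, choose a small $\zeta\in\Rr u$ with $[e_j,\zeta]>0$. By \eqref{eq:port}, the two points
$$
(a\one_j-f_j)\cdot e-\zeta\qquad\text{and}\qquad((a-1)\one_j-f_j)\cdot e+\zeta
$$
are mapped by $\Sigma$ to $ae_j-\zeta$ and $ae_j+\zeta$. We may assume that both lie in $W$: since $W$ is convex, it contains the point $((a-1)\one_j-f_j)\cdot e$ whenever it contains the corresponding points for $a$ and for $0$, and the latter holds after increasing $A$ once and for all at the outset. The two points form an output link of weight $\pm\one_j$, according to their order. Concatenating such links with chains of weight zero proves the claim.

\emph{Step 2: the points $z_j$.} Fix $\gamma$. Choose regular points $z,z'\in W$ with $\Sigma z-s_\gamma\in\Rr u$ and $z'-p_\gamma\in\Rr u''$. Join $z$ to $z'$ by a chain of weight $\kappa_\gamma+\sigma(z)$. By inserting trivial links, we may write this chain as $z=z_1,z_2,\dots,z_{2n-1}=z'$ with $n\geq2$, where input and output links alternate and the first link is an input link. Then (3) holds.

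Put $r_j=2A-z_{j+1}$ for $0\leq j<2n$. We have to construct $R$ with $R(s_j)=r_j$. By construction there are real numbers $a_l,b_l$ such that
$$
s_{2l+1}-s_{2l}=a_lu,\qquad r_{2l+1}-r_{2l}=b_lu'',\qquad0\leq l<n.
$$
By (3),
$$
\sum_{j=0}^{2n-1}(-1)^js_j-\sum_{j=0}^{2n-1}(-1)^jr_j=s_\gamma+\kappa_\gamma\cdot e-p_\gamma=0.
$$
The first sum is parallel to $u$ and the second to $u''$. So both vanish, that is,
\begin{equation}\label{eq:zerosum}
\sum_la_l=\sum_lb_l=0.
\end{equation}

We now perturb the chain. Put $x_l=[u'',z_{2l+1}]$ and $y_l=[u,s_{2l}]$. The numbers $x_{n-1}$ and $y_0$ are fixed by $p_\gamma$ and $s_\gamma$. The remaining $x_l$ and $y_l$ can be varied freely by small amounts. They determine the points $z_j$, and the vectors $\sigma(z_j)$ do not change. For $l\leq n-2$ we have
\begin{align*}
(a_0+\dots+a_l)[u'',u]&=x_l+\text{const},\\
(b_0+\dots+b_l)[u,u'']&=-y_{l+1}+\text{const}.
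\end{align*}
Hence a generic perturbation of all the chains achieves the following.
\begin{itemize}
\item For each $\gamma$, the $n$ partial sums of the $a_l$ are distinct, and so are the $n$ partial sums of the $b_l$.
\item The pairs $\{s_{2l},s_{2l+1}\}$, for all $l$ and all $\gamma$, lie on distinct lines parallel to $u$.
\item The pairs $\{r_{2l},r_{2l+1}\}$, for all $l$ and all $\gamma$, lie on distinct lines parallel to $u''$.
\end{itemize}

\emph{Step 3: the shears.} Let $(c_0,\dots,c_{n-1})=(1,\dots,1,1-n)$. By \eqref{eq:zerosum} there are closed polygonal lines $(s_j')$ and $(r_j')$, indexed modulo $2n$, with
\begin{align*}
s_{2l+1}'-s_{2l}'&=a_lu,& s_{2l+2}'-s_{2l+1}'&=c_lu',\\
r_{2l+1}'-r_{2l}'&=b_lu'',& r_{2l+2}'-r_{2l+1}'&=c_lu'.
\end{align*}
The partial sums of each of the sequences $(a_l)$, $(b_l)$ and $(c_l)$ are distinct. So, in each polygonal line, the edges of a given direction lie on distinct lines. After translating the polygonal lines generically, this remains true for all $\gamma$ together.

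We apply Lemma~\ref{lem:rearrange} three times, to all $\gamma$ at once.
\begin{itemize}
\item In the direction $u$, translate each pair $\{s_{2l},s_{2l+1}\}$ to $\{s_{2l}',s_{2l+1}'\}$.
\item In the direction $u'$, translate each pair $\{s_{2l+1}',s_{2l+2}'\}$ to $\{r_{2l+1}',r_{2l+2}'\}$.
\item In the direction $u''$, translate each pair $\{r_{2l}',r_{2l+1}'\}$ to $\{r_{2l},r_{2l+1}\}$.
\end{itemize}
For small $\theta$ the fifteen directions have increasing arguments in $(\pi-\phi,\pi)$, and the composition $R$ satisfies (1). Each pair consists of one even and one odd index, and it stays in a single strip at each step. This gives (2).
\end{proof}

\begin{remark}\label{rem:A}
The only requirement on $A$ in Proposition~\ref{prop:wires} is that $W$ contain a sufficiently large disc about the origin, whose radius depends only on $e$.
\end{remark}

\section{Proof of Theorem~\ref{th:main2}}\label{sec:proof2}

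We use the following observation to choose $Q$. Approximate $K$ by a smooth strictly convex body, and circumscribe about it the polygon whose sides have a given finite set of directions. If the gaps between these directions are small, then the polygon has short sides and is close to $K$. So is every polygon $P_\ep$ built from it with small $\ep$. We may prescribe finitely many of the directions, as well as the parity of their number. To all the other sides we assign the identity shear.

Take the circuit of $F$, with its constants $L$, $\eta$ and $c_\gamma$. Let $e_1,\dots,e_k$ be the directions of its lines, and define $\Sigma$, $s_\gamma$ and $p_\gamma$ as in Section~\ref{sec:shears}. Choose a generic unit vector $u$ with argument between $\arg e_k$ and $\pi$. By Lemma~\ref{lem:rearrange}, there is a composition $R$ of five shears with $R(s_\gamma)=\eta^{-1}p_\gamma$ for every wire. In each of these shears, every wire has a strip of its own.

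Choose $Q$ with an even number $M$ of sides, carrying first the $k$ slides and then the five shears. Put $\la=\eta^{1/M}$, so that $h_M(\zeta)=h_0(\eta\zeta)$. Suppose that $\gamma$ enters a node and $\gamma'$ leaves it. Let $\zeta$ be small and on the side given by the label. By \eqref{eq:node} and Lemma~\ref{lem:scaling},
\begin{equation}\label{eq:turn}
T_{P_\ep,\la}^M\,h_0(p_\gamma+\zeta)=h_0\big(p_{\gamma'}+\eta\zeta+E_{\gamma'}\big),
\end{equation}
where $E_{\gamma'}=O(\ep)$ is a constant which comes only from the five shears.

Move the vertices used by $\gamma'$ in the first two of these shears along the corresponding sides of $Q$. The two directions are independent, and no other wire uses these vertices. So motions of size $O(\ep^2)$ achieve $E_{\gamma'}=\ep c_{\gamma'}$. By Lemma~\ref{lem:scaling}(3), the identity \eqref{eq:turn} still holds for the resulting polygon $P$.

Let $z\in X\setminus\Gamma$. Its local coordinates $\zeta_t$ are bounded independently of $z$, so \eqref{eq:turn} applies to $\zeta=\ep\zeta_t$ when $\ep$ is small. By Lemma~\ref{lem:circuit}, each turn replaces $\ep\zeta_t$ by $\ep\zeta_{t+1}$. Put
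$$
h(z)=h_0\big(p_{\gamma_0}+\ep(z-z_{\nu_0})\big),\qquad N=LM.
$$
Then $T_{P,\la}^Nh(z)=h(F(z))$ and $\la^N=\mu$. At intermediate times the orbit is either near another vertex of $Q$, or within $O(\ep^2)$ of $h_0(p_\gamma)$ for some $\gamma\neq\gamma_0$. Hence $N$ is the first return time.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:attractors}]
We use the following facts about the contracted rotations $f(x)=\mu x+b\bmod1$; see \cite{LN18}. Given $\mu\in(0,1)$ and an irrational $\alpha$, there is $b$ such that $f$ is injective and is semi-conjugate to the rotation by $\alpha$ through a continuous monotone map $\psi$ of the circle. If $G_0$ is the open interval left out by the image of $f$, then $f$ is continuous on each interval $G_j=f^j(G_0)$, and $\psi$ is constant on each $G_j$.

Let $F=f\times f$. It is a piecewise homothety with four rectangular pieces, and in this case $\Gamma$ is empty. All points of the open rectangle $G_0\times G_j$ follow the same itineraries under iteration, so they have a common $\omega$-limit set $\Omega_j$. On $\Omega_j$ we have $\psi(y)-\psi(x)=j\alpha$, while $\psi(x)$ takes every value. So the sets $\Omega_j$ are infinite and pairwise disjoint.

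Now apply Theorem~\ref{th:main2}. The points of $h(G_0\times G_j)$ have the same itinerary under $T_{P,\la}$, and hence a common $\omega$-limit set. It meets $h(\overline X)$ in $h(\Omega_j)$.
\end{proof}

\section{Proof of Theorem~\ref{th:main1}}\label{sec:proof1}

Throughout this section $\la=1$. Let
$$
e=(1,\;2+i,\;1+i,\;1+2i,\;i),
$$
and consider the three integer relations
$$
\tau_1=\one_2-2\cdot\one_1-\one_5,\qquad\tau_2=\one_3-\one_1-\one_5,\qquad\tau_3=\one_4-\one_1-2\cdot\one_5 .
$$
They satisfy $\tau_j\cdot e=0$. After the table is perturbed, these three combinations will become the small vectors $t_1,t_2,t_3$ which define the island. For $k\in\Zz^3$ we write $k\cdot\tau=\sum_jk_j\tau_j\in\Zz^5$.

Take the circuit of Lemma~\ref{lem:torus}. Its lines are parallel to $e_1$ or $e_5$. Define $\tilde s_\gamma$ and $\tilde p_\gamma$ as in Section~\ref{sec:shears}, and put
$$
\kappa_\gamma=\tilde p_\gamma-\tilde s_\gamma+k_\gamma\cdot\tau\qquad(\gamma\neq\gamma_0).
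$$
Fix a small $\phi>0$. Let $B$ be a large integer and $A=B+\frac34$. We take $B$ so large that $W$ contains the closed unit discs about all $p_\gamma$, as well as the disc in Remark~\ref{rem:A}. In order to touch the table, we replace the wire $\gamma_0$ by three wires:
$$
\begin{array}{c|c|c|c}
 &\text{start}&\text{end}&\kappa\\ \hline
\gamma_1&s_{\gamma_0}&B&B\one_1-\tilde s_{\gamma_0}+k_{\gamma_0}\cdot\tau\\
\gamma_2&B+\frac12&B+\frac12-i&-\one_5\\
\gamma_3&B+1+i&p_{\gamma_0}&\tilde p_{\gamma_0}-(B+1)\one_1-\one_5
\end{array}
$$
Case (2) of Lemma~\ref{lem:corner} leads from the end of $\gamma_1$ to the start of $\gamma_2$. Case (3) leads from the end of $\gamma_2$ to the start of $\gamma_3$. Since $B$ is large, the slides by $e_2,\dots,e_5$ do not act near these two starting points.

For every wire, $\kappa_\gamma\cdot e$ is the difference between its end and its start. So Proposition~\ref{prop:wires} provides a composition $R$ of fifteen shears.

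Choose $Q$ as in Section~\ref{sec:proof2}, but with the degenerate side of Lemma~\ref{lem:corner}, which carries the slide by $e_1$. The other four slides and the fifteen shears are carried by later sides, in order. We take $M$ odd, counting the degenerate side. Then
$$
h_M(\zeta)=h_0(2A-\zeta),
$$
so that one turn around $Q$ is modelled by the map $2A-R\circ\Sigma$. If $\phi$ was chosen small enough, the polygons $P_\ep$ can be taken $\delta$-close to $K$. We may also give extra jumps to one of the fifteen shears, far away from all the points that we use. Each extra jump adds one vertex. Hence the number $d$ of vertices of $P_\ep$ can be any sufficiently large integer.

Let $m_*-1$ be the index of the side carrying the last slide. By Proposition~\ref{prop:wires}(1) there is $\rho>0$ such that, for every wire, the closed disc of radius $\rho$ about its start follows the same strips as its centre during all $2n$ turns. We take $\rho$ so small that the discs stay in $W$ at the points $z_1,\dots,z_{2n-1}$, and that Lemma~\ref{lem:corner} applies to the final disc. By Lemmas~\ref{lem:scaling} and~\ref{lem:corner}, we can fix $\ep$ so small that the images of these discs under $h_{m_*}$ see the corresponding vertices of $P_\ep$ at every step.

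Now let $P$ range over a small neighbourhood $\VV$ of $P_\ep$ in $\PP_d$, with its vertices labelled in the same way. For $m<m_*$, let $v_m$ be the vertex of the strip on which $S_m$ is the identity. If $S_m$ is the $j$-th slide, let $v_m'$ be its other vertex and put
$$
\hat e_j=\frac{2(-1)^{m+1}}{\ep}\,(v_m'-v_m).
$$
Define charts adapted to $P$ by
$$
\hat h_0(\zeta)=O+\ep\zeta,\qquad\hat h_{m+1}=2v_m-\hat h_m\quad(m<m_*).
$$
In these charts the reflection in $v_m$ is the identity, and the reflection in $v_m'$ is the translation by $\hat e_j$. The line through $v_m$ and $v_m'$ is parallel to $\hat e_j$. We choose the point $O$ so that, for $j=1$ and $j=5$, this line passes through $\zeta=0$ in the chart $\hat h_m$. This determines $O$, continuously in $P$. For $P=P_\ep$ we have $\hat h_m=h_m$ and $\hat e=e$.

\begin{lemma}\label{lem:exact}
Let $\VV$ be small enough and $P\in\VV$. If $\zeta$ is within $\rho$ of the start of a wire $\gamma$, then the orbit of $\hat h_{m_*}(\zeta)$ arrives, after $2nM-m_*$ steps, exactly at
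$$
\hat h_0(\zeta+\kappa_\gamma\cdot\hat e).
$$
\end{lemma}

\begin{proof}
Seeing a vertex is an open condition on the point and the polygon. By compactness, the orbit uses the same sequence of vertices as for $P_\ep$. Now $\hat h_{m_*}(\zeta)$ is obtained from $\hat h_0(\zeta)$ by the reflections in $v_0,\dots,v_{m_*-1}$. Prefixing these reflections, we obtain a sequence of $2n$ complete turns. Let $w_{j,m}$ be the vertex used at the side $m$ in the turn $j$. Since $M$ is odd, the composition of all these reflections is the translation by
$$
2\sum_{m=0}^{M-1}(-1)^{m+1}\sum_{j=0}^{2n-1}(-1)^jw_{j,m}.
$$
If $S_m$ is the identity, the inner sum vanishes. If $S_m$ is one of the fifteen shears, it vanishes by Proposition~\ref{prop:wires}(2). If $S_m$ is the $l$-th slide, then $w_{0,m}=v_m$, and $w_{j,m}=v_m+\sigma_l(z_j)(v_m'-v_m)$ for $j\geq1$. By Proposition~\ref{prop:wires}(3), the total translation is $\ep\,\kappa_\gamma\cdot\hat e$.
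\end{proof}

The passages through the nodes are exact as well. Near the end of a wire, all the inequalities which decide the vertex seen are strict on a compact disc, with one exception. The exception is the comparison between the two vertices of the slide attached to the node, and this is decided by the side of the line through them. By the choice of $O$, the computation leading to \eqref{eq:node} therefore holds with $\hat e$ in place of $e$:
\begin{equation}\label{eq:nodehat}
T_P^{m_*}\,\hat h_0(\tilde p_\gamma\cdot\hat e+\zeta)=\hat h_{m_*}(\tilde s_{\gamma'}\cdot\hat e+\zeta)
\end{equation}
for small $\zeta$ on the side of $\Rr\hat e_j$ given by the label.

In the same way, cases (2) and (3) of Lemma~\ref{lem:corner} persist for $P\in\VV$. In case (2) the condition $\im\zeta>0$ becomes $[\hat e_1,\zeta]>0$. Put $V=\hat h_0^{-1}(v_0)$ and $V'=\hat h_0^{-1}(v_0')$, so that $2V-2V'=\hat e_1$. Read from the chart $\hat h_0$ to the chart $\hat h_{m_*}$, the two cases are the maps
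\begin{equation}\label{eq:flips}
\zeta\mapsto2V'-\zeta\qquad\text{and}\qquad\zeta\mapsto2V-\zeta .
\end{equation}

Let $J(x+iy)=x\hat e_1+y\hat e_5$. This real linear map preserves orientation. Define $t(P)\in\Cc^3$ by
$$
t_j(P)=J^{-1}(\tau_j\cdot\hat e).
$$
Then $t(P_\ep)=0$. Moving the vertex $v_m'$ of the second, third or fourth slide changes one of $\hat e_2,\hat e_3,\hat e_4$ freely and leaves $J$ unchanged. So $P\mapsto t(P)$ is a submersion. Since $\TT$ is an open cone, the set
$$
\UU=\{P\in\VV\colon t(P)\in\TT\}
$$
is open and non-empty. By shrinking $\VV$, we make $H_{t(P)}$ and all local coordinates as small as we please.

Let $P\in\UU$ and $t=t(P)$. Let $z$ be a point of $H_t$ which has an itinerary, so that in particular $\im z>0$. We follow the orbit of
$$
\Phi(z):=\hat h_0(B\hat e_1+Jz).
$$
By \eqref{eq:flips} and Lemma~\ref{lem:exact} for the wire $\gamma_2$, its coordinate becomes successively
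$$
2V'-B\hat e_1-Jz,\qquad2V'-B\hat e_1-\hat e_5-Jz,\qquad(B+1)\hat e_1+\hat e_5+Jz .
$$
The wire $\gamma_3$ then carries it to $\tilde p_{\gamma_0}\cdot\hat e+Jz$. Recall that $z$ is its own local coordinate $\zeta_0$, because $z_{\nu_0}=0$.

For every wire $\gamma\neq\gamma_0$ of the circuit we have
$$
\kappa_\gamma\cdot\hat e=(\tilde p_\gamma-\tilde s_\gamma)\cdot\hat e+J(k_\gamma\cdot t)=(\tilde p_\gamma-\tilde s_\gamma)\cdot\hat e+Jc_\gamma .
$$
By \eqref{eq:nodehat} and Lemmas~\ref{lem:circuit} and~\ref{lem:exact}, the orbit therefore follows the itinerary of $z$. It reaches the node $\nu_l$ along a wire $\gamma$ with coordinate $\tilde p_\gamma\cdot\hat e+J\zeta_l$. Finally, the wire $\gamma_1$ brings it to the coordinate $B\hat e_1+J\zeta_L$, that is, to the point $\Phi(F_t(z))$. The number of steps is bounded independently of $z$.

The first step of this orbit is the reflection in $v_0'$. Put
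$$
H_P=2v_0'-\Phi(H_t).
$$
This is a small polygon near $h_0(A-\frac14)$, which is the midpoint of the side $[v_0',v_0]$ of $P_\ep$. The base of $H_t$ is real, and $\hat h_0(\Rr\hat e_1)$ is the line through $v_0'$ and $v_0$. Hence the corresponding side of $H_P$ is contained in the side $[v_0',v_0]$ of $P$.

The orbit does not meet $H_P$ at intermediate times. Indeed, consider its other points near $q_0$, in the chart $h_0$. Up to small errors, they lie in $W$, or in the reflection of $W$ about $A$ or $A-\frac12$, or at one of the points $A-\frac34$, $A+\frac14$ and $A-\frac14-i$. All of these are at distance at least $\frac14$ from $A-\frac14$. So the first return map to $H_P$ is conjugate to $F_t$ by the affine map $2v_0'-\Phi$. Thus $H_P$ is a toral island, which proves (1).

The translation of $\Cc/\Lambda_t$ by $t_3$ is minimal if and only if $[t_1,t_2]$, $[t_2,t_3]$ and $[t_3,t_1]$ are rationally independent. This holds for almost every $t$. Since $P\mapsto t(P)$ is a submersion, it holds for almost every $P\in\UU$. This proves (2) and completes the proof of Theorem~\ref{th:main1}.
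\qed

\end{document}
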